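# Bogoliubov–de Gennes dynamics of resonant Fermi gases with many flavours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the time-dependent Bogoliubov–de Gennes equation from the Schrödinger equation of a three-dimensional Fermi gas with contact attraction and $N$ flavours, as $N\to\infty$. The gas is regularized on a lattice of spacing $\ell$, with the coupling renormalized so that the scattering length stays fixed. All estimates are uniform as $\ell\to0$, with no relation between $\ell$ and $N$. The result covers the whole BEC–BCS crossover, including unitarity. It holds for inhomogeneous data and for all times, with an error of order $N^{-1/2}$. We also prove that the ground state energy density converges to its BCS value, uniformly in $\ell$ and in the volume.

## 1 Introduction

Consider a three-dimensional gas of spin-$1/2$ fermions which come in $N$ flavours and interact through a contact attraction. To regularize the interaction, we place the gas on the periodic lattice $\Lambda=\ell\mathbb Z^3/L\mathbb Z^3$, with $L\ge1$ and $L/\ell\in\mathbb N$. We write $\int dx=\ell^3\sum_{x\in\Lambda}$, and $\int dk=L^{-3}\sum_k$ for the sum over the dual lattice. Let $a_{j,x}$ and $d_{j,x}$ annihilate a particle of flavour $j$ at $x$, with spin up and spin down respectively. The Hamiltonian is

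$$
\mathcal H=\sum_{j=1}^N\int dx\,\big[a^*_{j,x}((\epsilon+U)a_j)_x+d^*_{j,x}((\epsilon+U)d_j)_x\big]-g\int dx\,B_x^*B_x,\qquad B_x=\frac1{\sqrt N}\sum_{j=1}^Nd_{j,x}a_{j,x}. \tag{1.1}
$$

Here $\epsilon$ is minus the lattice Laplacian, with symbol $\epsilon(k)=2\ell^{-2}\sum_{i=1}^3(1-\cos\ell k_i)$, and $U$ is a real external potential. For $N=1$ this is the attractive Hubbard model.

The coupling must be tuned if the interaction is to survive the limit $\ell\to0$. We set

$$
\frac1g=\int\frac{dk}{2(\epsilon(k)+1)}+\nu, \tag{1.2}
$$

with $\nu\in\mathbb R$ bounded. As $L\to\infty$ and $\ell\to0$, this corresponds to a scattering length $a_s$ given by $8\pi\nu=1-1/a_s$. Varying $\nu$ takes the gas from weakly bound Cooper pairs, through the unitary point $a_s=\infty$, to tightly bound molecules.

The standard effective description of this crossover is BCS theory [Le, GPS]. The state of one flavour is described by an orthogonal projection $\Gamma_t$ on $L^2(\Lambda)\oplus L^2(\Lambda)$, whose upper right block $\alpha_t$ is the pairing matrix. It evolves according to the Bogoliubov–de Gennes (BdG) equation

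$$
i\partial_t\Gamma_t=[\mathsf H_t,\Gamma_t],\qquad 
\mathsf H_t=\begin{pmatrix}\epsilon+U&-\Delta_t\\-\overline{\Delta_t}&-\epsilon-U\end{pmatrix},\qquad \Delta_t(x)=g\,\alpha_t(x,x). \tag{1.3}
$$

The coupling $g$ is of order $\ell$, while $\alpha_t(x,x)$ is of order $1/\ell$. The gap $\Delta_t$ is therefore of order one, and it is the only nonlinear term in the equation.

For $N=1$, equation (1.3) is an uncontrolled approximation. Nikolić and Sachdev [NS] and Veillette, Sheehy and Radzihovsky [VSR] introduced the flavours in order to control it. They argued, by a formal saddle point expansion, that BCS theory is exact for the zero-range gas as $N\to\infty$. Deriving BCS theory from a many-body Hamiltonian with local interactions is a long-standing problem in mathematical physics; see [HS1, HS2].

Let us describe the rigorous results closest to ours. BCS theory is exact for reduced Hamiltonians, in which collective pair modes interact across the whole sample [Bo, TW, BP]. For potentials in the mean-field regime, Hartree–Fock dynamics was derived in [BPS], and singular potentials were studied in [PRSS, CLS]. These works have no pairing. Marcantoni, Porta and Sabin [MPS] derived the Hartree–Fock–Bogoliubov equation for regular potentials and initial data with pairing. In their scaling the pairing field vanishes as the number of particles grows, and they note that under stronger assumptions it can be dropped without affecting the error bound. Other works take BCS theory as their starting point and study its short-range limit [BHS1] or its low-density limit [HS1, HSc, BHS2].

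On a fixed lattice, $N\to\infty$ is a classical limit of a familiar kind [HL, Ya]. However, the on-site interaction has strength $g\ell^{-3}\sim\ell^{-2}$. The usual Gronwall argument then produces a factor $e^{C|t|/\ell^2}$, and it gives nothing for the zero-range gas, where $\ell\to0$ is taken first.

In this paper we remove the dependence on $\ell$. Suppose that the gas starts in a quasi-free state satisfying two energy bounds, stated in Assumption 3.1. Let $\Gamma_{\Psi_t}$ be the generalized density matrix of one flavour in the many-body state at time $t$. We prove that

$$
\|\Gamma_{\Psi_t}-\Gamma_t\|_{\rm HS}^2+\int dx\,\Big\|\Big(\frac{g}{\sqrt N}B_x-\Delta_t(x)\Big)\Psi_t\Big\|^2\le\frac{\exp(Ce^{C|t|})}{N}\qquad\text{for all }t\in\mathbb R,
$$

with $C$ independent of $N$, $\ell$ and $L$. To our knowledge, this is the first derivation of the BdG equation with a renormalized contact interaction from many-body dynamics. We also prove the corresponding statement for the ground state energy in the thermodynamic limit.

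The method comes from [MPS], which builds on [BPS]. One counts quasi-particles relative to a moving quasi-free state with pairing. The effective equation cancels the largest terms in the time derivative of this number. The rest is estimated through Hilbert–Schmidt bounds that are propagated along the effective flow. In our setting the cancellation removes a term that diverges as $\ell\to0$, and the propagated bounds describe the short-distance singularity of $\alpha_t$.

The remaining terms still contain the fluctuations of $gB_x$, which the number of quasi-particles does not control. We therefore also follow the energy of the fluctuations, as is done for bosons in [LNS, BOS]. This energy is the difference of two divergent terms, so no part of the kinetic energy can be spared to bound the attraction. Lower bounds for contact interactions are known to be delicate [MS1, MS2]. The one we need is Lemma 2.2, which combines a heat semigroup with the Pauli principle.

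Section 2 introduces the formalism and proves the estimates for Fock space operators. Section 3 states the results. In Section 4 we compute the growth of the fluctuations, propagate the bounds on the BdG solution and prove that the fluctuation energy is coercive. Sections 5 and 6 contain the proofs of the two theorems. Appendix A gives initial data satisfying our assumption.

## 2 Fock space, Bogoliubov transformations and the pair operator

### 2.1 Lattice and Fock space

Integral kernels are taken with respect to $dx$, and $\delta_x=\ell^{-3}\mathbb 1_{\{x\}}$. We set $\hat f(k)=\int dx\,e^{-ikx}f(x)$, $\langle k\rangle=(1+\epsilon(k))^{1/2}$ and $\|f\|_{H^s}=\|\langle k\rangle^s\hat f\|_2$. The constants $c,C$ never depend on $N$, $\ell$ or $L$.

The function $\sqrt{\epsilon(k)}$ is subadditive and comparable to the distance $|k|$ from the origin of the dual lattice. For $1\le R\le\pi/\ell$, the ball $\{|k|\le R\}$ has measure comparable to $R^3$. Dyadic summation then gives, for $0<a,b<3<a+b$ and $s>0$,

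$$
\int dk\,\langle k\rangle^{-a}\langle P-k\rangle^{-b}\le C\langle P\rangle^{3-a-b},\qquad \int dk\,e^{-s\langle k\rangle^2}\le Cs^{-3/2}. \tag{2.1}
$$

Let $I(m)=\frac12\int dk\,(\epsilon(k)+m)^{-1}$. Then $I(1)\ge c/\ell$, so $0<g\le C\ell$ for small $\ell$. Restricting the integral for $I(1)-I(m)$ to $|k|^2\le m$, we also get

$$
g^{-1}-I(m)\ge\nu+c\sqrt m\qquad\text{for }2\le m\le\ell^{-2}. \tag{2.2}
$$

**Lemma 2.1 (Sobolev and Hardy inequalities).** *Let $G_{m,x}=(\epsilon+m)^{-1}\delta_x$. Uniformly in $m\ge1$ and $x\in\Lambda$,*

$$
\|f\|_6+\|G_{m,x}f\|_2\le C\|f\|_{H^1},\qquad \|f\|_3+\|f(\epsilon+1)^{-1/2}\|\le C\|f\|_{H^{1/2}}.
$$

*In the last term $f$ acts by multiplication and $\|\cdot\|$ is the operator norm.*

*Proof.* We use the following result [Va]. If a symmetric sub-Markov semigroup satisfies $\|e^{-sh}\|_{1\to\infty}\le Cs^{-3/2}$ for all $s>0$, then $h^{-\sigma/2}$ maps $L^2$ to $L^{6/(3-2\sigma)}$ for $0<\sigma<3/2$, with a norm depending only on $C$ and $\sigma$. By (2.1) this applies to $h=\epsilon+1$, and gives the $L^6$ and $L^3$ bounds. The operator bound follows from these by Hölder's inequality.

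In momentum space, $G_{m,x}(\epsilon+1)^{-1/2}$ has a kernel bounded by $\langle k-k'\rangle^{-2}\langle k'\rangle^{-1}$. It is bounded by (2.1) and the Schur test with the function $\langle k\rangle^{-3/2}$. ∎

The operators $a_{j,x},d_{j,x}$ act on a finite-dimensional fermionic Fock space, with $\{a_{j,x},a_{j',y}^*\}=\delta_{jj'}\delta_x(y)$ and the same relation for $d$. For a normalized vector $\Psi$ and a family of operators $O_x$, we write

$$
\langle O\rangle_\Psi=\langle\Psi,O\Psi\rangle,\qquad \|O\|_\Psi^2=\int dx\,\|O_x\Psi\|^2.
$$

### 2.2 Quasi-free states and the Bogoliubov–de Gennes equation

Let $\mathfrak H=L^2(\Lambda)\oplus L^2(\Lambda)$. Let $P_1,P_2$ be the projections on the two summands, and set $\sigma_3=P_1-P_2$. Operators on $L^2(\Lambda)$ act on both summands. We put $\delta_{x,1}=(\delta_x,0)$ and $\delta_{x,2}=(0,\delta_x)$. The fields

$$
\psi_j(f)=\int dx\,\big(\overline{f_1(x)}\,a_{j,x}+\overline{f_2(x)}\,d^*_{j,x}\big),\qquad f\in\mathfrak H,
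$$

obey the canonical anticommutation relations. In particular $\|\psi_j(f)\|=\|f\|$.

Let $\mathbb Q$ be the linear map with $\mathbb Q(|f\rangle\langle h|)=\sum_j\psi_j^*(f)\psi_j(h)$. It satisfies $[\mathbb Q(X),\mathbb Q(Y)]=\mathbb Q([X,Y])$. The generalized density matrix $0\le\Gamma_\Psi\le1$ is defined by $\langle\mathbb Q(X)\rangle_\Psi=N\operatorname{tr}X\Gamma_\Psi$. The vacuum has density matrix $P_2$. With

$$
\mathsf e_x=|\delta_{x,2}\rangle\langle\delta_{x,1}|,\qquad \mathsf M(f)=\int dx\,\big(f(x)\mathsf e_x^*+\overline{f(x)}\mathsf e_x\big)=\begin{pmatrix}0&f\\\bar f&0\end{pmatrix},
$$

we have $B_x=N^{-1/2}\mathbb Q(\mathsf e_x)$.

Now fix an orthogonal projection $\Gamma$ on $\mathfrak H$. The operators $\psi_j((1-\Gamma)f)$ and $\psi_j^*(\Gamma f)$ are the quasi-particle annihilation operators. They are obtained from the original ones by a Bogoliubov transformation $R_\Gamma$. Their common kernel is spanned by a quasi-free state $\Omega_\Gamma$, whose density matrix is $\Gamma$. We set

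$$
\Xi=\Gamma-P_2,\qquad S=1-2\Gamma=\sigma_3-2\Xi,\qquad {:}\mathbb Q(X){:}=\mathbb Q(X)-N\operatorname{tr}X\Gamma.
$$

The number of quasi-particles is $\mathcal N_\Gamma={:}\mathbb Q(S){:}$.

Every operator on $\mathfrak H$ splits as $X=X^{\rm d}+X^{\rm o}$, where $X^{\rm d}$ commutes with $S$ and $X^{\rm o}$ anticommutes with it. If $X=X^{\rm d}\ge0$, then ${:}\mathbb Q(SX){:}$ is a sum of quasi-particle occupation numbers with nonnegative coefficients. Hence, for self-adjoint $X=X^{\rm d}$,

$$
X\ge0\ \Longrightarrow\ {:}\mathbb Q(SX){:}\ge0,\qquad\qquad \pm{:}\mathbb Q(X){:}\le\|X\|\,\mathcal N_\Gamma. \tag{2.3}
$$

Let $\alpha=\Gamma_{12}$, $\Delta(x)=g\alpha(x,x)$ and $\mathsf H=(\epsilon+U)\sigma_3-\mathsf M(\Delta)$. Since $\Gamma^2=\Gamma$, we have $\Xi^2=\operatorname{diag}(\Xi_{11},-\Xi_{22})$. The number of particles per flavour is therefore $\operatorname{tr}\Xi^2=\operatorname{tr}\sigma_3\Xi$, and the BCS energy is

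$$
\mathcal E(\Gamma)=\operatorname{tr}(\epsilon+U)\Xi^2-g\int dx\,|\alpha(x,x)|^2.
$$

Equation (1.3) is an ordinary differential equation on the compact set of projections, so its solutions are global. It conserves the energy, because $\frac{d}{dt}\mathcal E=\operatorname{tr}\mathsf H\dot\Gamma=0$. It conserves $\operatorname{tr}\Xi^2$, because $\int dx\,\overline{\Delta(x)}\alpha(x,x)$ is real.

Finally, let $b_x=N^{-1/2}{:}\mathbb Q(\mathsf e_x){:}$, so that $gb_x=gB_x-\sqrt N\Delta(x)$. Substituting in (1.1) gives

$$
\mathcal H=N\mathcal E(\Gamma)+{:}\mathbb Q(\mathsf H){:}-g\int dx\,b_x^*b_x. \tag{2.4}
$$

We define the energy of the fluctuations by

$$
\mathcal L_\Gamma=\mathcal H-N\mathcal E(\Gamma)-\mathbb Q(\mathsf H^{\rm o})={:}\mathbb Q(\mathsf H^{\rm d}){:}-g\int dx\,b_x^*b_x. \tag{2.5}
$$

### 2.3 Estimates for Fock space operators

**Lemma 2.2 (Pair inequality).** *Let $A_{j,x},D_{j,x}$ be operators with $\{A_{j,x},D_{j,y}\}=0$. Suppose that $\int dx\,f(x)A_{j,x}$ and $\int dx\,f(x)D_{j,x}$ have norm at most $\|f\|_2$, for all $f$. Let $h>0$ be a real symmetric operator on $L^2(\Lambda)$, and set $A^s_j=e^{-sh}A_j$, $D_j^s=e^{-sh}D_j$. For an interval $J\subset(0,\infty)$, define*

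$$
B_x^J=-\frac1{\sqrt N}\sum_j\int_Jds\,\partial_s\big(D^s_{j,x}A^s_{j,x}\big),\qquad I_J=\sup_x\int_Jds\,e^{-2sh}(x,x),\qquad h_J=2\int_Jds\,h^2e^{-2sh}.
$$

*Then*

$$
\|B^J\|_\Psi^2\le I_J\,\langle\mathbb T(h_J)\rangle_\Psi,\qquad \mathbb T(h):=\sum_j\int dx\,dy\,h(x,y)\big(A^*_{j,x}A_{j,y}+D^*_{j,x}D_{j,y}\big).
$$

*For $J=(0,\infty)$ one has $B_x^J=N^{-1/2}\sum_jD_{j,x}A_{j,x}$, $I_J=\frac12\sup_xh^{-1}(x,x)$ and $h_J=h$.*

*Proof.* We have

$$
-\partial_s(D^s_{j,x}A^s_{j,x})=D^s_{j,x}(hA^s_j)_x-A^s_{j,x}(hD^s_j)_x.
$$

In both products, the left factor has norm at most $\|e^{-sh}\delta_x\|_2=e^{-2sh}(x,x)^{1/2}$. The Cauchy–Schwarz inequality in $j$ and $s$ gives

$$
\|B^J_x\Psi\|^2\le2I_J\sum_j\int_Jds\,\big(\|(hA_j^s)_x\Psi\|^2+\|(hD_j^s)_x\Psi\|^2\big).
$$

Integrating over $x$ proves the claim. ∎

We will apply the lemma to the original fields $a,d$, and also to

$$
A_{j,x}=\psi_j((1-\Gamma)\delta_{x,1}),\qquad D_{j,x}=\psi_j^*(\Gamma\delta_{x,2}). \tag{2.6}
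$$

These are the parts of $a_{j,x}$ and $d_{j,x}$ that annihilate quasi-particles. With the choice (2.6), and for self-adjoint $X$, set

$$
b^0_x=\frac1{\sqrt N}\sum_jD_{j,x}A_{j,x},\qquad r_x=b_x-b_x^0,\qquad c_x(X)=\frac1{\sqrt N}{:}\mathbb Q([\mathsf e_x,X]){:}\,,
$$

$$
n(x)=\sum_j\big(\|A_{j,x}\Psi\|^2+\|D_{j,x}\Psi\|^2\big),\qquad \rho_X(x)=\|X\delta_{x,1}\|^2+\|X\delta_{x,2}\|^2.
$$

**Lemma 2.3 (Regular terms).** *There is a numerical constant $C_1$ such that*

$$
\|r_x\Psi\|^2\le C_1\rho_\Xi(x)\big[n(x)+\rho_\Xi(x)\langle\mathcal N_\Gamma+1\rangle_\Psi\big],\qquad 
\|c_x(X)\Psi\|^2\le C_1\rho_X(x)\big[n(x)+\rho_\Xi(x)\langle\mathcal N_\Gamma+1\rangle_\Psi\big].
$$

*Proof.* If $\|F_j\|\le\kappa$ for all $j$, then

$$
\Big\|N^{-1/2}\sum_jF_jG_j\Psi\Big\|^2\le\kappa^2\sum_j\|G_j\Psi\|^2. \tag{2.7}
$$

We first deduce that, for all $f,h\in\mathfrak H$,

$$
\|N^{-1/2}{:}\mathbb Q(|f\rangle\langle h|){:}\,\Psi\|^2\le C\|f\|^2\|h\|^2\langle\mathcal N_\Gamma+1\rangle_\Psi. \tag{2.8}
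$$

Split $f$ and $h$ with $\Gamma$ and $1-\Gamma$. After normal ordering, three of the four terms have a quasi-particle annihilation operator on the right, and (2.7) applies. The fourth is the adjoint of a term $O=N^{-1/2}\sum_jO_j$ with two annihilation operators. Even operators of different flavours commute, so $\|[O,O^*]\|\le\|f\|^2\|h\|^2$. Since $\|O^*\Psi\|^2=\|O\Psi\|^2+\langle[O,O^*]\rangle_\Psi$, (2.8) follows.

Next, we have

$$
\psi_j(\delta_{x,1})=A_{j,x}+\psi_j(\Xi\delta_{x,1}),\qquad \psi_j^*(\delta_{x,2})=D_{j,x}-\psi_j^*(\Xi\delta_{x,2}).
$$

Insert these identities in $b_x$ and in

$$
\mathbb Q([\mathsf e_x,X])=\sum_j\big[\psi_j^*(\delta_{x,2})\psi_j(X\delta_{x,1})-\psi_j^*(X\delta_{x,2})\psi_j(\delta_{x,1})\big].
$$

In the terms of $r_x$ and $c_x(X)$ containing $A_{j,x}$ or $D_{j,x}$, normal ordering places that operator on the right, and we use (2.7). All other terms are covered by (2.8). ∎

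## 3 Main results

We first state the conditions on the initial datum.

**Assumption 3.1 (Short-distance structure).** *We have $|\nu|\le K$ and $\|U\|_\infty\le K$. The operator $\Gamma_0$ is an orthogonal projection on $\mathfrak H$, and the bounds*

$$
\operatorname{tr}X^2\le K,\qquad \operatorname{tr}\epsilon X^2-g\int dx\,|X_{12}(x,x)|^2\le K \tag{3.1}
$$

*hold for $X=\Gamma_0-P_2$ and for $X=-i[\mathsf H_0,\Gamma_0]$.*

For $X=\Gamma_0-P_2$, (3.1) says that the number of particles and the energy per flavour are bounded. The two terms in the energy are in general of order $1/\ell$, and only their difference is bounded. The second choice of $X$ imposes the same condition on the initial time derivative. By Appendix A, the assumption holds when a BCS equilibrium state is subjected to a change of the external potential.

**Theorem 3.2 (Dynamics).** *For every $K$ there are $\ell_0,C>0$ such that the following holds for all $\ell\le\ell_0$, $L\ge1$ and $N\ge1$. Let $\Gamma_t$ solve (1.3), with initial datum satisfying Assumption 3.1. Let $\Psi$ be a normalized vector, $\Psi_t=e^{-it\mathcal H}\Psi$, and*

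$$
\mathcal D=1+\langle\mathcal N_{\Gamma_0}\rangle_\Psi+\max\{\langle\mathcal L_{\Gamma_0}\rangle_\Psi,0\},\qquad \eta_t=\frac{\mathcal D}{N}\exp\big(Ce^{C|t|}\big).
$$

*Then, for all $t\in\mathbb R$,*

$$
\frac1N\langle\mathcal N_{\Gamma_t}\rangle_{\Psi_t}+\int dx\,\Big\|\Big(\frac g{\sqrt N}B_x-\Delta_t(x)\Big)\Psi_t\Big\|^2\le\eta_t,\qquad \|\Gamma_{\Psi_t}-\Gamma_t\|_{\rm HS}^2\le\eta_t. \tag{3.2}
$$

*Suppose in addition that $\Psi$ is invariant, up to a phase, under permutations of the flavours. Then every operator $O$ in the algebra generated by $k$ of the flavours satisfies*

$$
\big|\langle O\rangle_{\Psi_t}-\langle O\rangle_{\Omega_{\Gamma_t}}\big|\le4\|O\|\sqrt{k\eta_t}. \tag{3.3}
$$

*For the quasi-free initial state $\Psi=\Omega_{\Gamma_0}$ one has $\mathcal D=1$.*

**Remark 3.3.**

(i) For quasi-free data the number of quasi-particles stays of order one, while the number of particles is of order $N$. The pair field $gB_x/\sqrt N$ concentrates on the gap $\Delta_t(x)$. By (3.3), the correlations of finitely many flavours asymptotically obey Wick's rule.

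(ii) The initial state need not be quasi-free. The proof shows that $|\langle\mathbb Q(\mathsf H_0^{\rm o})\rangle_\Psi|\le C(N\langle\mathcal N_{\Gamma_0}\rangle_\Psi)^{1/2}$. Hence $\mathcal D=o(N)$ as soon as $\|\Gamma_\Psi-\Gamma_0\|_{\rm tr}\to0$ and $N^{-1}\langle\mathcal H\rangle_\Psi-\mathcal E(\Gamma_0)\to0$.

(iii) The limits $\ell\to0$ and $N\to\infty$ may be taken in any order. We compare the many-body state with the solution of (1.3) on the same lattice, and do not study the continuum limit of (1.3) itself. The constant $K$ bounds the number of particles per flavour, so Theorem 3.2 is not a statement at positive density in infinite volume. It gives no approximation for $N=1$.

Our second result holds at positive density. Given a chemical potential $\mu\in\mathbb R$ and a constant gap $\Delta>0$, set

$$
\xi=\epsilon-\mu,\qquad E=\sqrt{\xi^2+\Delta^2},\qquad e_{\rm BCS}=-\int dk\,\frac{(E(k)-\xi(k))^2}{2E(k)}.
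$$

**Theorem 3.4 (Ground state energy).** *Let $U=-\mu$, and suppose that the gap equation $g^{-1}=\int dk\,(2E(k))^{-1}$ holds. There are $\ell_0,C>0$, locally uniform in $(\mu,\Delta)$, such that for all $\ell\le\ell_0$, $L\ge1$ and $N\ge1$,*

$$
e_{\rm BCS}-CN^{-2/27}\le\frac{\inf\operatorname{spec}\mathcal H}{NL^3}\le e_{\rm BCS}.
$$

**Remark 3.5.** The gap equation is of the form (1.2) with bounded $\nu$. For $\mu>0$, every scattering length arises from some $\Delta>0$. Thus every limit point of the energy density, as $L\to\infty$ and then $\ell\to0$, lies within $CN^{-2/27}$ of Leggett's value [Le]. At unitarity, this says that the Bertsch parameter of the $N$-flavour gas tends to the BCS value $0.59\ldots$, as predicted in [NS, VSR]. Those works predict a correction of order $1/N$, and we do not expect our exponent to be optimal.

## 4 The fluctuation dynamics

In this section we work under the assumptions of Theorem 3.2, and constants depend only on $K$. All objects of Section 2 refer to $\Gamma=\Gamma_t$, and expectations are taken in $\Psi_t$. We write $\mathcal N=\mathcal N_{\Gamma_t}$ and $\mathcal L=\mathcal L_{\Gamma_t}$. Thus $\langle\mathcal N\rangle$ is the expected number of particles along the fluctuation dynamics $R_{\Gamma_t}^*e^{-it\mathcal H}R_{\Gamma_0}$ used in [MPS].

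Let $\Theta=\partial_t\Gamma_t$. The BdG equation can be written as

$$
\Theta=\Theta^{\rm o}=-iS\mathsf H^{\rm o}. \tag{4.1}
$$

In particular $(\mathsf H^{\rm o})^2=\Theta^2$. We will use the derivation

$$
\nabla_tX=\dot X+i[\mathsf H,X].
$$

It satisfies $\nabla_t\Gamma=0$, $\nabla_t\mathsf H=\dot{\mathsf H}=-\mathsf M(\dot\Delta)$ and $\frac d{dt}\operatorname{tr}X=\operatorname{tr}\nabla_tX$.

### 4.1 Growth of fluctuations

The first identity below is the counterpart of [MPS, Proposition 4.1].

**Proposition 4.1 (Growth of fluctuations).** *We have*

$$
\frac d{dt}\langle\mathcal N\rangle=-4\operatorname{Im}\int dx\,\langle gb_x\Psi_t,c_x(\Xi)\Psi_t\rangle, \tag{4.2}
$$

$$
\frac d{dt}\langle\mathcal L\rangle=\big\langle{:}\mathbb Q((\dot{\mathsf H})^{\rm d}){:}\big\rangle-2\operatorname{Im}\int dx\,\langle gb_x\Psi_t,c_x(\mathsf H^{\rm o})\Psi_t\rangle. \tag{4.3}
$$

*Proof.* Let $X$ be self-adjoint and time-dependent. By (2.4), and since $\frac d{dt}\operatorname{tr}X\Gamma=\operatorname{tr}(\nabla_tX)\Gamma$,

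$$
\frac d{dt}\langle{:}\mathbb Q(X){:}\rangle=\langle{:}\mathbb Q(\nabla_tX){:}\rangle+2\operatorname{Im}\int dx\,\Big\langle gb_x\Psi_t,\Big(c_x(X)+\sqrt N\operatorname{tr}\mathsf e_x[X,\Gamma]\Big)\Psi_t\Big\rangle. \tag{4.4}
$$

Take first $X=S$. Then $\nabla_tS=0$ and $[S,\Gamma]=0$. Since $[\mathsf e_x,\sigma_3]=2\mathsf e_x$, we have $c_x(S)=2b_x-2c_x(\Xi)$. The term $2b_x$ does not contribute to the imaginary part, and (4.2) follows.

Take next $X=\mathsf H^{\rm o}$. Then $\nabla_tX=(\dot{\mathsf H})^{\rm o}$ and $\operatorname{tr}\mathsf e_x[X,\Gamma]=i\dot\Delta(x)/g$. The last term of (4.4) contributes

$$
2\sqrt N\operatorname{Re}\int dx\,\dot\Delta(x)\langle b_x^*\rangle=-\langle{:}\mathbb Q(\dot{\mathsf H}){:}\rangle.
$$

Both $\langle\mathcal H\rangle$ and $\mathcal E(\Gamma_t)$ are conserved, and $\operatorname{tr}\mathsf H^{\rm o}\Gamma=0$. So (4.3) follows from (2.5). ∎

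### 4.2 Propagation of the short-distance structure

By (2.2), we can fix $m\ge2$ such that $g^{-1}-I(m)\ge1$ for all small $\ell$. Set $\omega=\epsilon+m$. For kernels $\beta,\beta'$ on $\Lambda\times\Lambda$, define

$$
q(\beta,\beta')=\langle\beta,(\omega_x+\omega_y)\beta'\rangle-g\int dx\,\overline{\beta(x,x)}\,\beta'(x,x).
$$

For self-adjoint $X$ on $\mathfrak H$, set $\Delta_X(x)=gX_{12}(x,x)$ and

$$
\|X\|_*^2=\operatorname{tr}\omega X^2-g^{-1}\|\Delta_X\|_2^2=\|\omega^{1/2}X_{11}\|_{\rm HS}^2+\|\omega^{1/2}X_{22}\|_{\rm HS}^2+q(X_{12},X_{12}).
$$

**Lemma 4.2.** *The form $q$ is positive, and*

$$
\|X\|_{\rm HS}+\|\omega^{1/2}X\|+\|\Delta_X\|_{H^{1/2}}+\|\sqrt{\rho_X}\|_{H^1}\le C\|X\|_*.
$$

*Proof.* We use the usual decomposition for contact interactions [DFT]. Let $\beta=X_{12}$, with Fourier transform $\hat\beta(k,k')$ in both variables, and write

$$
\beta=\beta_{\rm r}+\beta_{\rm s},\qquad \hat\beta_{\rm s}(k,k')=\frac{\hat\Delta_X(k+k')}{\omega(k)+\omega(k')}.
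$$

Expanding the square gives

$$
q(\beta,\beta)=\langle\beta_{\rm r},(\omega_x+\omega_y)\beta_{\rm r}\rangle+\int dP\,\tau(P)|\hat\Delta_X(P)|^2,
$$

where, with $k'=P-k$,

$$
\tau(P)=\frac1g-\int\frac{dk}{\omega(k)+\omega(k')}=\frac1g-I(m)+\int dk\,\frac{(\omega(k)-\omega(k'))^2}{4\omega(k)\omega(k')(\omega(k)+\omega(k'))}.
$$

In particular $\tau\ge1$. If $\epsilon(P)\ge Cm$, the last integrand is at least $c/\epsilon(P)$ on the set $\epsilon(k)\le\epsilon(P)/16$. Hence $\tau(P)\ge c\langle P\rangle$. This proves the positivity of $q$ and the bound on $\Delta_X$.

For any kernel $Z$, the function $x\mapsto\|Z(x,x+\cdot)\|_2$ has $H^1$ norm at most $\|\langle k+k'\rangle\hat Z\|_2$, by the triangle inequality. For $Z=X_{11},X_{22},\beta_{\rm r}$, this is at most $C\|X\|_*$, since $\langle k+k'\rangle\le\langle k\rangle+\langle k'\rangle$. For $Z=\beta_{\rm s}$, (2.1) gives

$$
\|\langle k+k'\rangle\hat\beta_{\rm s}\|_2^2\le C\int dP\,\langle P\rangle|\hat\Delta_X(P)|^2.
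$$

The same bounds hold for $X_{21}=\beta^*$. This proves the estimates on $\sqrt{\rho_X}$ and on $\|X\|_{\rm HS}=\|\sqrt{\rho_X}\|_2$.

For the operator norm, only $\beta_{\rm s}$ and its adjoint need attention, since the other pieces are bounded in Hilbert–Schmidt norm. The momentum kernel of $\omega^{1/2}\beta_{\rm s}$ is bounded by $|\hat\Delta_X(k+k')|\langle k'\rangle^{-1}$. Applying Lemma 2.1 to the function with Fourier transform $|\hat\Delta_X|$ gives $\|\omega^{1/2}\beta_{\rm s}\|\le C\|\Delta_X\|_{H^{1/2}}$. The adjoint is treated in the same way. ∎

**Proposition 4.3 (Propagation of the short-distance structure).** *For all $t\in\mathbb R$ and all $f$,*

$$
\|\Xi\|_*\le C,\qquad \|\mathsf M(f)^{\rm d}\|\le C\|f\|_{H^{1/2}},\qquad \|S\mathsf H^{\rm d}-\omega^{\rm d}\|\le C, \tag{4.5}
$$

$$
\|\Theta\|_*\le Ce^{C|t|}. \tag{4.6}
$$

*Proof.* We have $\|\Xi\|_*^2=\mathcal E(\Gamma)+\operatorname{tr}(m-U)\Xi^2$, which is bounded by the conservation laws. By Lemma 4.2, $\|\omega^{1/2}\Xi\|$ and $\|\Delta\|_{H^{1/2}}$ are bounded as well.

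Now use $P_1\Gamma=P_1\Xi$ and $P_2(1-\Gamma)=-P_2\Xi$. They show that every term in $\mathsf M(f)^{\rm d}$ contains a factor $\Xi$ next to $f$ or $\bar f$. Hence

$$
\|\mathsf M(f)^{\rm d}\|\le C\|f\omega^{-1/2}\|\,\|\omega^{1/2}\Xi\|\le C\|f\|_{H^{1/2}}.
$$

The same identities give

$$
S(\omega\sigma_3)^{\rm d}-\omega^{\rm d}=-2\Xi P_2\omega P_2\Xi-2\Xi P_1\omega P_1\Xi=-2\Xi\omega\Xi,
$$

which is bounded. Since $\mathsf H=\omega\sigma_3+(U-m)\sigma_3-\mathsf M(\Delta)$, this proves (4.5).

To prove (4.6) we use a higher-order energy, in the spirit of [PTV]. Let

$$
\mathcal E_2=\operatorname{tr}\mathsf HS\Theta^2-g^{-1}\|\dot\Delta\|_2^2.
$$

Note that $\dot\Delta=\Delta_\Theta$, and that $\Theta^2$ commutes with $S$. So (4.5) implies

$$
\big|\mathcal E_2-\|\Theta\|_*^2\big|\le C\|\Theta\|_{\rm HS}^2. \tag{4.7}
$$

*Step 1: interpolation.* We claim that

$$
\|\Theta\|_{\rm HS}^2\le C\|\Theta\|_*. \tag{4.8}
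$$

Write the BdG equation as

$$
i\Theta=[\omega\sigma_3,\Xi]-[\mathsf M(\Delta),P_2]+Z,\qquad Z=[(U-m)\sigma_3-\mathsf M(\Delta),\Xi]. \tag{4.9}
$$

By Lemmas 2.1 and 4.2,

$$
\|Z\|_{\rm HS}\le C\|\Xi\|_{\rm HS}+2\|\Delta\|_3\|\sqrt{\rho_\Xi}\|_6\le C.
$$

Take the Hilbert–Schmidt scalar product of (4.9) with $\Theta$, and consider the first two terms on the right. Their diagonal blocks contribute at most

$$
2\sum_{i=1,2}\|\omega^{1/2}\Theta_{ii}\|_{\rm HS}\|\omega^{1/2}\Xi_{ii}\|_{\rm HS}.
$$

Their off-diagonal blocks contribute at most $2|q(\Theta_{12},\alpha)|$. By the Cauchy–Schwarz inequality for $q$, both contributions are bounded by $C\|\Theta\|_*\|\Xi\|_*$. This proves (4.8).

*Step 2: the time derivative.* From (4.1) we get $\nabla_t\Theta=-iS(\dot{\mathsf H})^{\rm o}$. Since $S$ anticommutes with $\Theta$ and $(\dot{\mathsf H})^{\rm o}$,

$$
\frac d{dt}\operatorname{tr}\mathsf HS\Theta^2=\operatorname{tr}(\dot{\mathsf H})^{\rm d}S\Theta^2+i\operatorname{tr}(\dot{\mathsf H})^{\rm o}[\mathsf H^{\rm d},\Theta].
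$$

On the other hand, $\dot\Theta=-i[\mathsf H,\Theta]-i[\dot{\mathsf H},\Gamma]$ and $\operatorname{tr}\dot{\mathsf H}[\dot{\mathsf H},\Gamma]=0$. Also $[\mathsf H^{\rm o},\Theta]=2iS\Theta^2$. Therefore

$$
-\frac d{dt}\,g^{-1}\|\dot\Delta\|_2^2=\operatorname{tr}\dot{\mathsf H}\dot\Theta=-i\operatorname{tr}(\dot{\mathsf H})^{\rm o}[\mathsf H^{\rm d},\Theta]+2\operatorname{tr}(\dot{\mathsf H})^{\rm d}S\Theta^2.
$$

Adding the two identities gives

$$
\dot{\mathcal E}_2=3\operatorname{tr}(\dot{\mathsf H})^{\rm d}S\Theta^2.
$$

By (4.5), Lemma 4.2 and (4.8),

$$
|\dot{\mathcal E}_2|\le C\|\dot\Delta\|_{H^{1/2}}\|\Theta\|_{\rm HS}^2\le C\|\Theta\|_*^2.
$$

By (4.7) and (4.8), $\|\Theta\|_*^2\le2\mathcal E_2+C$. At $t=0$, $\mathcal E_2$ is bounded by Assumption 3.1. Gronwall's lemma gives (4.6). ∎

### 4.3 Coercivity of the fluctuation energy

Set $Y=1+\|\Theta\|_*^2$ and $W=\rho_\Xi+\rho_\Theta/Y$. Lemma 4.2 and (4.5) give

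$$
\|\sqrt W\|_{H^1}\le C,\qquad \|W\|_2\le C, \tag{4.10}
$$

uniformly in time.

**Proposition 4.4 (Coercivity).** *There are $\ell_0,c,C_0>0$ such that, for $\ell\le\ell_0$ and all $t$,*

$$
F:=\langle\mathcal L\rangle+C_0\langle\mathcal N+1\rangle\ge c\Big(\|gb\|_{\Psi_t}^2+\int dx\,W(x)n(x)+\langle\mathcal N+1\rangle\Big).
$$

*Proof.* By (4.10) and Lemma 2.1, we can fix $\delta>0$ such that

$$
\delta W\le\tfrac12(\epsilon+1),\qquad \delta\int dy\,W(y)G_{m',x}(y)^2\le1\quad\text{for all }m'\ge1,\ x\in\Lambda.
$$

Next fix $\lambda\ge\max\{2,8C_1/\delta\}$, with $C_1$ from Lemma 2.3. By (2.2), we can choose $m'$ and then $\ell_0$ so that

$$
g^{-1}\ge I(m')+1+\lambda,\qquad gC_1\le\delta/4\qquad\text{for }\ell\le\ell_0.
$$

Let $h=\epsilon+m'-\delta W$, let $G=(\epsilon+m')^{-1}$ and let $V=\delta W$. The resolvent identity gives

$$
h^{-1}=G+GV^{1/2}\big(1-V^{1/2}GV^{1/2}\big)^{-1}V^{1/2}G\le G+2GVG.
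$$

Hence $\frac12h^{-1}(x,x)\le I(m')+1$. Apply Lemma 2.2 to the fields (2.6). Since $(I(m')+1)^{-1}-g\ge\lambda g^2$, we obtain

$$
\langle\mathbb T(\epsilon+m')\rangle-g\|b^0\|_{\Psi_t}^2\ge\delta\int dx\,Wn+\lambda\|gb^0\|_{\Psi_t}^2. \tag{4.11}
$$

For these fields, $\mathbb T(\epsilon+m')={:}\mathbb Q(SX){:}$, with

$$
X=(1-\Gamma)P_1(\epsilon+m')(1-\Gamma)+\Gamma P_2(\epsilon+m')\Gamma.
$$

By (4.5), $X\le(\epsilon+m')^{\rm d}\le S\mathsf H^{\rm d}+C$. So (2.3) gives

$$
{:}\mathbb Q(\mathsf H^{\rm d}){:}\ge\mathbb T(\epsilon+m')-C\mathcal N. \tag{4.12}
$$

It remains to replace $b^0$ by $b=b^0+r$. We have

$$
g\|b\|_{\Psi_t}^2\le g\|b^0\|_{\Psi_t}^2+\frac\lambda2\|gb^0\|_{\Psi_t}^2+\Big(\frac2\lambda+g\Big)\|r\|_{\Psi_t}^2.
$$

By Lemma 2.3 and (4.10),

$$
\|r\|_{\Psi_t}^2\le C_1\int dx\,Wn+C\langle\mathcal N+1\rangle.
$$

Our choices ensure that $(2/\lambda+g)C_1\le\delta/2$. Together with (2.5), (4.11) and (4.12), this yields

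$$
\langle\mathcal L\rangle\ge\|gb^0\|_{\Psi_t}^2+\frac\delta2\int dx\,Wn-C\langle\mathcal N+1\rangle.
$$

The claim follows, since $\|gb\|_{\Psi_t}\le\|gb^0\|_{\Psi_t}+g\|r\|_{\Psi_t}$. ∎

## 5 Proof of Theorem 3.2

By (4.1), $\rho_{\mathsf H^{\rm o}}=\rho_\Theta\le YW$. Lemma 2.3, (4.10) and Proposition 4.4 therefore give

$$
\|c(\Xi)\|_{\Psi_t}^2\le CF,\qquad \|c(\mathsf H^{\rm o})\|_{\Psi_t}^2\le CYF.
$$

Moreover, (2.3), (4.5) and Lemma 4.2 give

$$
\big|\big\langle{:}\mathbb Q((\dot{\mathsf H})^{\rm d}){:}\big\rangle\big|\le C\|\dot\Delta\|_{H^{1/2}}\langle\mathcal N\rangle\le CY^{1/2}F.
$$

Insert these bounds in Proposition 4.1 and use (4.6). We find

$$
|\dot F|\le CY^{1/2}F\le Ce^{C|t|}F.
$$

Since $F(0)\le C\mathcal D$, we get $F(t)\le\mathcal D\exp(Ce^{C|t|})$. The first bound in (3.2) now follows from Proposition 4.4.

The second bound follows from $0\le\Gamma_{\Psi_t}\le1$:

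$$
\|\Gamma_{\Psi_t}-\Gamma_t\|_{\rm HS}^2\le\operatorname{tr}\Gamma_{\Psi_t}+\operatorname{tr}\Gamma_t-2\operatorname{tr}\Gamma_t\Gamma_{\Psi_t}=\frac{\langle\mathcal N\rangle}N.
$$

At $t=0$, this inequality and $\|\mathsf H^{\rm o}\|_{\rm HS}=\|\Theta\|_{\rm HS}\le C$ also prove the estimate in Remark 3.3(ii).

For (3.3), let $\Pi$ project on the states in which the $k$ chosen flavours contain no quasi-particles. By the symmetry of $\Psi_t$,

$$
\|(1-\Pi)\Psi_t\|^2\le k\langle\mathcal N\rangle/N\le k\eta_t.
$$

The operator $O'=O-\langle O\rangle_{\Omega_{\Gamma_t}}$ satisfies $\Pi O'\Pi=0$ and $\|O'\|\le2\|O\|$. Hence $|\langle O'\rangle|\le4\|O\|\,\|(1-\Pi)\Psi_t\|$, which is (3.3).

Finally, if $\Psi=\Omega_{\Gamma_0}$, then $\langle\mathcal N_{\Gamma_0}\rangle_\Psi=0$ and $\langle\mathcal L_{\Gamma_0}\rangle_\Psi=-g\|b\|_\Psi^2\le0$. So $\mathcal D=1$. ∎

## 6 Proof of Theorem 3.4

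In this section constants depend on $\mu$ and $\Delta$, and $\mathbb T$ refers to the original fields $a,d$. We set $\mathcal V=NL^3$ and $\phi_x=gB_x$. We will use

$$
c\langle k\rangle^2\le E(k)\le C\langle k\rangle^2,\qquad 0\le E(k)-\xi(k)\le C\langle k\rangle^{-2}.
$$

**Upper bound.** Let

$$
\Gamma_{\rm BCS}=\tfrac12\Big(1-E^{-1}\big(\xi\sigma_3-\mathsf M(\Delta)\big)\Big). \tag{6.1}
$$

This is a projection with $g\alpha(x,x)=\Delta$, by the gap equation. Its energy is

$$
\mathcal E(\Gamma_{\rm BCS})=L^3\int dk\,\Big[\frac{\xi(E-\xi)}E-\frac{\Delta^2}{2E}\Big]=L^3e_{\rm BCS}.
$$

By (2.4), the state $\Omega_{\Gamma_{\rm BCS}}$ has energy at most $\mathcal Ve_{\rm BCS}$.

From now on $\Psi$ is a ground state. In particular $\langle\mathcal H\rangle\le0$.

**A priori bounds.** Let $h=\xi-1+M\mathbb 1_{\{\epsilon\le M\}}$. For large $M$ and $\ell\le M^{-1/2}$, we have $h>0$ and, as in (2.2),

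$$
\int\frac{dk}{2h}\le I(1)+C-c\sqrt M\le\frac1g-1.
$$

Lemma 2.2 then gives $\langle\mathbb T(h)\rangle-g\|B\|_\Psi^2\ge\|\phi\|_\Psi^2$. The Pauli principle gives $\mathbb T(\mathbb 1_{\{\epsilon\le M\}})\le C\mathcal V$. Since $\mathcal H=\mathbb T(\xi)-g\int dx\,B_x^*B_x$, we conclude that

$$
\langle\mathbb T(1)\rangle+\|\phi\|_\Psi^2\le C\mathcal V. \tag{6.2}
$$

**Smoothing of the pair field.** Let $a^s_j=e^{-sE}a_j$ and $d_j^s=e^{-sE}d_j$, and let

$$
p(s)=\int dk\,e^{-2sE}\le Cs^{-3/2}.
$$

The gap equation reads $\int_0^\infty p(s)\,ds=1/g$.

Let $R\ge1$. We claim that there are operators $\tilde\phi_x=N^{-1/2}\sum_jz_{j,x}$, with $z_{j,x}$ an even operator of flavour $j$, such that

$$
\|z_{j,x}\|\le CR^2,\qquad \|\phi-\tilde\phi\|_\Psi^2\le C\mathcal V/R. \tag{6.3}
$$

If $R>1/\ell$, take $\tilde\phi=\phi$, for which $\|z_{j,x}\|\le g\ell^{-3}\le C\ell^{-2}$.

Otherwise, apply Lemma 2.2 with $h=E$ to the intervals $J_1=(0,R^{-2})$ and $J_2=(R^{-2},\infty)$. We have $B^{J_1}+B^{J_2}=B$, $I_{J_1}+I_{J_2}=1/g$ and $h_{J_1}+h_{J_2}=E$. Hence

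$$
\sum_{i=1,2}I_{J_i}\Big\|\frac{B^{J_i}}{I_{J_i}}-\phi\Big\|_\Psi^2=\sum_{i=1,2}\frac{\|B^{J_i}\|_\Psi^2}{I_{J_i}}-g\|B\|_\Psi^2\le\langle\mathcal H+\mathbb T(E-\xi)\rangle\le C\mathcal V.
$$

Take $\tilde\phi=B^{J_2}/I_{J_2}$. Then $z_{j,x}=d^{s}_{j,x}a^{s}_{j,x}/I_{J_2}$, with $s=R^{-2}$. Since $I_{J_2}\ge cR$ and $p(R^{-2})\le CR^3$, (6.3) follows.

**A sum of squares.** We pair two squares whose leading terms cancel, as in Erdahl's $T_2$ condition [Er]. Let $E_\pm=(E\pm\xi)/2$, let $0<s_1\le1$, and let $\chi(s)=\mathbb 1_{\{s\ge s_1\}}$. Consider

$$
2\sum_j\int_0^\infty\! ds\int dx\,\bigg[\Big\|\Big((E_+a_j^s)_x-\frac{d_{j,x}^{s*}\phi_x}{2\sqrt N}\Big)\Psi\Big\|^2+\Big\|\Big((E_-a_j^s)_x^*+\frac{\chi(s)\,d^s_{j,x}\tilde\phi_x^*}{2\sqrt N}\Big)\Psi\Big\|^2\bigg].
$$

Add the same expression with $(a^s,d^s)$ replaced by $(d^s,-a^s)$. To expand the result, introduce

$$
B'_x(s)=\frac1{\sqrt N}\sum_j\big[d^s_{j,x}(E_-a_j^s)_x+(E_-d_j^s)_xa^s_{j,x}\big],\qquad 
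n^s_x=\frac1{2N}\sum_j\big(a^{s*}_{j,x}a^s_{j,x}+d^{s*}_{j,x}d^s_{j,x}\big).
$$

Note that $0\le n_x^s\le p(s)$. The expansion produces three types of terms.

- The terms without $\phi$ or $\tilde\phi$ give $\langle\mathbb T(\xi)\rangle-\mathcal Ve_{\rm BCS}$, because $(E_+^2-E_-^2)/E=\xi$ and $2\int dk\,E_-^2/E=-e_{\rm BCS}$.
- The cross terms give $-2g\|B\|_\Psi^2+\mathcal R_1$, because $E_+=E-E_-$.
- The remaining terms give $g\|B\|_\Psi^2+\mathcal R_2$, by the anticommutation relations and the gap equation.

Here

$$
\mathcal R_1=2\operatorname{Re}\int_0^\infty\! ds\int dx\,\big\langle\phi_x^*B'_x(s)-\chi(s)B'_x(s)\tilde\phi_x^*\big\rangle,
$$

$$
\mathcal R_2=\int_0^\infty\! ds\int dx\,\big\langle\chi(s)\tilde\phi_xn_x^s\tilde\phi_x^*-\phi_x^*n_x^s\phi_x\big\rangle.
$$

Since the total is nonnegative,

$$
\langle\mathcal H\rangle\ge\mathcal Ve_{\rm BCS}-\mathcal R_1-\mathcal R_2. \tag{6.4}
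$$

**The remainders.** The operators $(E_-a_j^s)_x$ and $(E_-d_j^s)_x$ have norm at most $Ce^{-s\Delta}$, because $E_-$ is square integrable. By (2.7) and (6.2),

$$
\|B'(s)\|_\Psi\le Ce^{-s\Delta}\mathcal V^{1/2}.
$$

Even operators of different flavours commute, so

$$
\|[\tilde\phi_x^*,B_x'(s)]\|\le CR^2e^{-s\Delta}p(s)^{1/2}.
$$

For $s\ge s_1$, write the integrand of $\mathcal R_1$ as $\langle(\phi-\tilde\phi)^*B'+[\tilde\phi^*,B']\rangle$. Using (6.2) and (6.3), we get

$$
\mathcal R_1\le C\mathcal V\big(s_1+R^{-1/2}+R^2/N\big).
$$

In $\mathcal R_2$, the part $s<s_1$ is nonpositive. For $s\ge s_1$ we use

$$
\tilde\phi\,n^s\tilde\phi^*-\tilde\phi^*n^s\tilde\phi=n^s[\tilde\phi,\tilde\phi^*]+[\tilde\phi,n^s]\tilde\phi^*-[\tilde\phi^*,n^s]\tilde\phi.
$$

The right-hand side has norm at most $CR^4p(s)$, because

$$
\|[\tilde\phi,\tilde\phi^*]\|\le CR^4,\qquad \|[\tilde\phi,n^s]\|\le CR^2p(s)N^{-1/2},\qquad \|\tilde\phi\|\le CR^2N^{1/2}.
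$$

By (6.2) and (6.3), we also have

$$
\int dx\,\big\langle\tilde\phi_x^*n_x^s\tilde\phi_x-\phi_x^*n_x^s\phi_x\big\rangle\le Cp(s)\mathcal VR^{-1/2}.
$$

Since $\int_{s_1}^\infty p(s)\,ds\le Cs_1^{-1/2}$, we obtain

$$
\mathcal R_2\le C\mathcal Vs_1^{-1/2}\big(R^{-1/2}+R^4/N\big).
$$

Choosing $R=N^{2/9}$ and $s_1=N^{-2/27}$ in (6.4) proves the theorem. ∎

## Appendix A. Check of Assumption 3.1 for a change of the external potential

**Proposition A.1.** *Let $|\nu|\le K$ and let $\ell$ be small. Let $\Gamma_0$ be a stationary solution of (1.3) for a potential $U_0$ with $\|U_0\|_\infty\le K$, and suppose that $\Xi=\Gamma_0-P_2$ satisfies (3.1). Let $U=U_0+w$, where $w$ and its lattice gradient are bounded by $K$. Then Assumption 3.1 holds for the potential $U$, with a constant depending only on $K$.*

*Proof.* By stationarity, the initial time derivative is $\Theta=-i[w\sigma_3,\Xi]$. It is enough to bound $\|\Theta\|_*$. The diagonal blocks are controlled by $\|\Xi\|_*$, because $\|\omega^{1/2}w\,\omega^{-1/2}\|\le C$.

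The off-diagonal block is $-if\alpha$, with $f(x,y)=w(x)+w(y)$. The contact term in $q$ commutes with multiplication by $f$. Summation by parts therefore gives

$$
q(f\alpha,f\alpha)\le\operatorname{Re}q(f^2\alpha,\alpha)+C\|\alpha\|_{\rm HS}^2.
$$

Now apply (4.9) to the stationary solution, with potential $U_0$. It gives $q(\beta,\alpha)=-\langle\beta,Z_{12}\rangle$ for all $\beta$, with $\|Z\|_{\rm HS}\le C$. Hence $q(f\alpha,f\alpha)\le C$. ∎

The proposition covers every stationary state in a bounded trap whose number of particles and energy are bounded. An explicit example is the state (6.1) on a torus of fixed side $L$, with $U_0=-\mu$. It commutes with its BdG Hamiltonian, and

$$
\operatorname{tr}\Xi^2=L^3\int dk\,(1-\xi/E)\le CL^3,\qquad \mathcal E(\Gamma_{\rm BCS})\le0.
$$

So it satisfies (3.1) uniformly in $\ell$. Its gap $\Delta$ is of order one. After the potential is switched on, $\dot\Delta_0(x)=-2iw(x)\Delta$, so the evolution is inhomogeneous whenever $w$ is not constant. Theorem 3.2 describes this evolution for all times, with $\mathcal D=1$.
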